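\documentclass[a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\title{Galvin's problem for first countable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pset}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\pr}[2]{\langle #1, #2 \rangle}
\newcommand{\cat}{{}^{\frown}}
\DeclareMathOperator{\ran}{ran}
\begin{document}
\begin{abstract}
We prove in ZFC that if a first countable Hausdorff space is not a countable union of scattered subspaces, then every finite coloring of its pairs takes at most three colors on a topological copy of the rationals. The number three is optimal. Two colors suffice in a class which contains the spaces treated by Raghavan--Todorcevic and by Inamdar, and also the Sorgenfrey line and all uncountable first countable compacta. Matching lower bounds show that, among regular spaces with a point-countable base, two colors suffice exactly when the space is not left-separated, and that, among regular first countable spaces of size $\aleph_1$, the number of colors can be bounded exactly when the space is not $\sigma$-scattered.
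\end{abstract}
\maketitle

\section{Introduction}
This paper is about the following question. In which topological spaces can every finite coloring of the pairs be reduced to a bounded number of colors on a topological copy of $\Q$? Sierpi\'nski's coloring \cite{Sierp} shows that the bound for $\R$ is at least two, and Galvin conjectured that it equals two. Baumgartner \cite{baum} showed that no bound exists in a countable space. Raghavan and Todorcevic \cite{RT} deduced Galvin's conjecture from large cardinals. Their theorem applies to every regular space that has a point-countable base and is not left-separated. Eisworth \cite{eis} weakened the large cardinal hypothesis, and Inamdar \cite{ina} eliminated it.

These results rely on the point-countable base. They say nothing about the Sorgenfrey line or the double arrow space, in which every subspace with such a base is countable. The problem of finding the optimal class of spaces was posed in \cite{RT}. We show here that first countability is enough: the only further assumption needed for a bound is that the space is not a countable union of scattered sets. In this generality the right bound is three, and we give a broad condition under which it drops to two. We also prove several converses.

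We close the introduction with a word on the method. The notions of a saturated pair of stationary sets and of a winner, and the plan of building a copy of $\Q$ from winners, come from \cite{RT}. Winners are found there by a game on the stationary tower. Inamdar finds them by varying the ideal among the fine normal ideals and using a rank argument inspired by Shelah. We use normality in a different way. Saturation is witnessed by pairs of sets that have \emph{codes}, and the codes are small enough to be elements of the countable models under consideration. Almost every model is then generic for these pairs, so neither games nor ranks are needed. In particular we obtain a short proof of Galvin's conjecture in ZFC. The second new ingredient is a notion of saturation between a stationary set and a \emph{sequence} of stationary sets. With it, the sets converging to a winner need not be pairwise saturated, and this is what removes the assumption on the base. The precise results are stated in Sections \ref{sec:degrees} and \ref{sec:optimal}.

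\section{Ramsey degrees within first countable spaces}\label{sec:degrees}
All spaces are Hausdorff. A \emph{copy of $\Q$} is a subspace homeomorphic to $\Q$. A space is \emph{scattered} if each non-empty subspace has an isolated point. It is \emph{$\sigma$-scattered} (\emph{$\sigma$-discrete}) if it is a countable union of scattered (discrete) subspaces. It is \emph{left-separated} if it has a well-ordering whose initial segments are closed. A base is \emph{point-countable} if each point lies in only countably many of its members.

\begin{Def}
The relation $X \rightarrow (\Q)^2_{l,t}$ says that for each $c:[X]^2 \rightarrow l$ there is a copy $Y \subseteq X$ of $\Q$ with $|c''[Y]^2| \leq t$. Let $\deg(X)$ be the least $t<\omega$ such that this holds for all $1\leq l<\omega$, and let $\deg(X)=\infty$ if there is no such $t$.
\end{Def}

Thus $\deg(X)$ is the $2$-dimensional Ramsey degree of $\Q$ in $X$. The strongest earlier result known to us is the following.

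\begin{Theorem}[Raghavan--Todorcevic \cite{RT} from large cardinals, Inamdar \cite{ina} in ZFC]\label{thm:old}
If $X$ is regular, has a point-countable base, and is not left-separated, then $\deg(X)\leq 2$.
\end{Theorem}

Our condition for two colors is phrased in terms of elementary submodels.

\begin{Def}\label{def:generic}
Let $X$ be a space and let $\chi$ be an uncountable regular cardinal with $\Pset(\Pset(X)) \in H(\chi)$. A \emph{model} is a countable $M \prec H(\chi)$ having $X$ and its topology as elements. A point $x \in X \setminus M$ is \emph{generic over $M$} if
\begin{enumerate}
\item[(G1)] whenever $\VV \in M$ is a family of open sets and $x \in \bigcup \VV$, there is $V \in \VV \cap M$ with $x \in V$.
\end{enumerate}
It is \emph{strongly generic over $M$} if in addition
\begin{enumerate}
\item[(G2)] whenever $Z \in M$ and $x \in Z \subseteq X$, we have $x \in \overline{Z \cap M}$.
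\end{enumerate}
We call $X$ \emph{reflective} if, for some such $\chi$, the models over which there is a strongly generic point form a stationary subset of $[H(\chi)]^{<\aleph_1}$.
\end{Def}

A space is \emph{bisequential} \cite{michael} if every ultrafilter converging to a point $x$ contains sets $Z_0 \supseteq Z_1 \supseteq \dotsb$ such that each neighborhood of $x$ includes some $Z_n$. First countable spaces are bisequential. Here is our main theorem. Like every result below except Theorem \ref{thm:four}, it uses no hypothesis beyond ZFC.

\begin{Theorem}\label{thm:main}
Let $X$ be a Hausdorff space.
\begin{enumerate}
\item If $X$ is first countable, or merely bisequential, and $X$ is not $\sigma$-scattered, then $2 \leq \deg(X) \leq 3$.
\item If $X$ is first countable and reflective, then $\deg(X)=2$.
\end{enumerate}
\end{Theorem}

A regular first countable space is scattered if and only if it contains no copy of $\Q$. So for these spaces the upper bound in (1) reads
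\[
X \rightarrow (\Q)^1_\omega \quad\text{implies}\quad X \rightarrow (\Q)^2_{l,3} \text{ for all finite } l.
\]
This is a topological counterpart of Todorcevic's theorem \cite{poset} that a partial order with $P \rightarrow (\omega)^1_\omega$ satisfies $P \rightarrow (\alpha)^2_l$ for all $\alpha<\omega_1$ and $l<\omega$. Part (2) has the following concrete instances, the first of which is Theorem \ref{thm:old}.

\begin{Cor}\label{cor:classes}
A first countable space $X$ has $\deg(X)=2$ in each of these cases:
\begin{enumerate}
\item[(a)] $X$ is regular, has a point-countable base, and is not left-separated;
\item[(b)] $X$ is separable, has no isolated points, and is not meager in itself;
\item[(c)] $X$ is hereditarily separable and not $\sigma$-scattered;
\item[(d)] $X$ is semi-metrizable (for example, a Moore space) and not $\sigma$-scattered.
\end{enumerate}
\end{Cor}

Indeed, Lemma \ref{lem:classes} shows that all of these spaces are reflective.

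\begin{Cor}
Every uncountable subspace of the Sorgenfrey line has degree $2$. If $X$ is regular, first countable, and either countably compact or \v{C}ech-complete, then $\deg(X)=2$ if and only if $X$ contains a copy of $\Q$. In particular, a first countable compact space has degree $2$ if and only if it is uncountable.
\end{Cor}
\begin{proof}
The Sorgenfrey line is hereditarily separable and its scattered subsets are countable, so (c) applies. For the second statement, the closure in $X$ of a copy of $\Q$ is a Baire space, and (b) applies to it. The third follows because scattered first countable compact spaces are countable.
\end{proof}

\section{Optimality of the classes}\label{sec:optimal}
The next result is the converse of Theorem \ref{thm:old}. It needs no assumption on the base.

\begin{Theorem}\label{thm:lower}
Every space $X$ has $\deg(X)\geq 2$. If $X$ is regular and left-separated, then $\deg(X) \geq 3$.
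\end{Theorem}

\begin{Example}\label{ex:tree}
Give the tree $X=\omega^{<\omega_1}$ its fine wedge topology, which has the base
\[
W_n(t)=\{t\} \cup \{s : t\cat\langle m\rangle \subseteq s \text{ for some } m \geq n\} \qquad (t \in X,\ n<\omega).
\]
This base is point-countable and consists of clopen sets. Any well-ordering which lists shorter sequences first shows that $X$ is left-separated. A decreasing sequence of cones $W_0(t)$ has a cone in its intersection, so $X$ is a Baire space. It has no isolated points, so its scattered subsets are nowhere dense, and hence $X$ is not $\sigma$-scattered. By Theorems \ref{thm:main} and \ref{thm:lower}, $\deg(X)=3$. Thus the bound in Theorem \ref{thm:main}(1) cannot be improved.
\end{Example}

Todorcevic and Weiss extended Baumgartner's negative result from countable spaces to $\sigma$-discrete metric spaces (unpublished; see \cite{RT}). We extend it further.

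\begin{Theorem}\label{thm:infinite}
Let $X$ be regular and $\sigma$-scattered. Suppose that either $|X| \leq \aleph_1$, or $X$ is first countable and hereditarily paracompact. Then there is $c:[X]^2 \rightarrow \omega$ which takes all values on every copy of $\Q$. Hence $\deg(X)=\infty$.
\end{Theorem}

The results stated so far combine to give exact answers in several classes.

\begin{Cor}\label{cor:exact}
Let $X$ be regular and first countable.
\begin{enumerate}
\item If $X$ has a point-countable base, then $\deg(X)=2$ if and only if $X$ is not left-separated.
\item If $X$ is hereditarily paracompact or $|X|\leq\aleph_1$, then $\deg(X)<\infty$ if and only if $\deg(X) \leq 3$, if and only if $X$ is not $\sigma$-scattered.
\item If the hypotheses of both (1) and (2) hold, then $\deg(X)$ is $2$ when $X$ is not left-separated, $\infty$ when $X$ is $\sigma$-scattered, and $3$ otherwise.
\end{enumerate}
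\end{Cor}

For arbitrary regular first countable spaces, the hypothesis of Theorem \ref{thm:main}(1) is optimal in the following sense. In a forcing extension, $X$ carries the topology generated by its old open sets.

\begin{Cor}\label{cor:forcing}
The following are equivalent for a regular first countable space $X$:
\begin{enumerate}
\item $X$ is not $\sigma$-scattered;
\item $\deg(X) \leq 3$ in every $\sigma$-closed forcing extension;
\item $\deg(X)<\infty$ in every $\sigma$-closed forcing extension.
\end{enumerate}
\end{Cor}

One would like Corollary \ref{cor:exact}(2) to hold with no side condition, so that $2$, $3$ and $\infty$ would be the only possible degrees. Under one of the hypotheses used in \cite{RT}, this is false even for spaces with a point-countable base.

\begin{Theorem}\label{thm:four}
If there is an uncountable strongly compact cardinal, then there is a zero-dimensional $\sigma$-discrete space $X$ with a point-countable base such that $\deg(X)=4$.
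\end{Theorem}

Two questions are left open. We do not know whether Theorem \ref{thm:four} needs a large cardinal. We also do not know whether every regular first countable space of degree $2$ has a reflective subspace, so the boundary between the degrees $2$ and $3$ is not determined here for all first countable spaces.

\section{Notation}
We follow \cite{Je} for set theory and \cite{eng} for topology. We write $f''A$ for the image of $A$ under $f$, and $c(x,y)$ for $c(\{x,y\})$. A \emph{fiber} of a function is the preimage of a single value. For a finite sequence $\sigma$, $|\sigma|$ is its length and $\ran(\sigma)$ is its set of entries. The set of countable subsets of $H$ is $[H]^{<\aleph_1}$. A statement holds for \emph{almost all} $M \in A$, where $A\subseteq [H]^{<\aleph_1}$, if the exceptions form a non-stationary set.

\section{Some preliminaries}
Recall from \cite{Je} that the non-stationary subsets of $[H]^{<\aleph_1}$ form a $\sigma$-ideal, that any given $h \in H$ belongs to almost all $M$, and that every club includes the family of all countable sets closed under some $g:H^{<\omega}\rightarrow H$. If $X \subseteq H$ and $T$ is stationary in $[X]^{<\aleph_1}$, then $\{M : M \cap X \in T\}$ is stationary in $[H]^{<\aleph_1}$. The pressing down lemma says that a choice function on a stationary set is constant on a stationary subset. We will often use it in the following form.

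\begin{Lemma}\label{lem:normal}
Let $\langle A_h : h \in I\rangle$ be subsets of $[H]^{<\aleph_1}$, where $I \subseteq H$. Then almost every $M$ lies outside all of the non-stationary sets $A_h$ with $h \in I\cap M$.
\end{Lemma}

We need two results from topology. One is Sierpi\'nski's theorem that a non-empty countable metrizable space without isolated points is homeomorphic to $\Q$ (see \cite{eng}). The other is used only for Corollary \ref{cor:classes}(a).

\begin{Theorem}[Fleissner \cite{fle}]\label{thm:fle}
If $X$ is regular, has a point-countable base, and is not left-separated, then the countable subsets of $X$ which are not closed form a stationary subset of $[X]^{<\aleph_1}$.
\end{Theorem}

\begin{Def}
A function $\varphi$ on $X$ is \emph{fragmented} if every non-empty $Z \subseteq X$ has a non-empty relatively open subset on which $\varphi$ is constant.
\end{Def}

The basic example comes from a well-ordered list of open sets. Send each point to the first entry of the list that contains it, and to a default value if there is none. This function is fragmented, because it is constant on the intersection of $Z$ with the first entry that meets $Z$, and on all of $Z$ if no entry does.

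\begin{Lemma}\label{lem:generic}
Suppose that $X$ is not $\sigma$-scattered, and let $\chi$ be as in Definition \ref{def:generic}. Then there are stationarily many models over which some point is generic.
\end{Lemma}
\begin{proof}
Write $H=H(\chi)$. Given a club, choose $g:H^{<\omega}\rightarrow H$ so that every countable set closed under $g$ is a model in that club. Fix a well-ordering of the open sets. For $x \in X$ define $h_x:H \rightarrow H$ as follows. If $\VV$ is a family of open sets covering $x$, then $h_x(\VV)$ is the first member of $\VV$ containing $x$. All other values of $h_x$ are $\emptyset$. Let $M_x$ be the least set closed under $g$ and $h_x$. It is a model in the club, and (G1) holds for $x$ and $M_x$. So it is enough to find $x$ with $x \notin M_x$.

Consider the closed terms in the countable language with a symbol for each $g{\upharpoonright}H^n$ ($n \geq 0$) and one more unary symbol $h$. Let $t(x)$ be the value of the term $t$ when $h$ is interpreted as $h_x$. Then $M_x$ is the set of all $t(x)$.

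We show by induction on $t$ that $x \mapsto t(x)$ is fragmented. Given a non-empty $Z$, pass finitely many times to relatively open subsets, so that the immediate subterms of $t$ become constant on $Z$. If $t$ begins with a symbol for $g$, then $t$ is now constant. If $t$ begins with $h$, then on $Z$ it agrees with $x \mapsto h_x(\VV)$ for a fixed $\VV \in H$. That function is constant or is an instance of the basic example.

It follows that each set $\{x : t(x)=x\}$ is scattered. These countably many sets do not cover $X$, and any $x$ outside their union satisfies $x \notin M_x$.
\end{proof}

\begin{Lemma}\label{lem:classes}
The spaces listed in Corollary \ref{cor:classes} are reflective.
\end{Lemma}
\begin{proof}
(a) By Theorem \ref{thm:fle}, for stationarily many models $M$ there is a point $x \in \overline{X \cap M}\setminus M$. Take a point-countable base in $M$. As observed in \cite{RT}, every basic set $U$ containing $x$ belongs to $M$, since it is one of the countably many basic sets containing some point of $M$. By elementarity, if $U$ is included in a member of $\VV \in M$, then it is included in a member of $\VV \cap M$. Likewise, if $U$ meets $Z \in M$, then it meets $Z \cap M$. This gives (G1) and (G2).

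(b) Being separable and first countable, $X$ has a countable $\pi$-base. Let $M$ be any model, and choose $x$ outside all nowhere dense sets in $M$. Then $x \notin M$. A family $\VV \in M$ of open sets has a countable subfamily $\VV_0 \in M$ whose union is dense in $\bigcup\VV$. The set $\bigcup \VV \setminus \bigcup \VV_0$ is nowhere dense, which gives (G1). A set $Z\subseteq X$ in $M$ has a countable subset $Z_0 \in M$ which meets every member of a fixed countable $\pi$-base that $Z$ meets. The set $Z \setminus \overline{Z_0}$ is nowhere dense, which gives (G2).

In the remaining cases, by Lemma \ref{lem:generic}, it suffices to verify (G2) for a point $x$ which is generic over $M$. Let $x \in Z \in M$. In case (c), $Z \cap M$ is dense in $Z$. In case (d), fix a semi-metric $d \in M$, that is, a symmetric distance function whose balls about each point form a neighborhood base at that point. Apply (G1) to the interiors of the balls of radius $1/n$ with centers in $Z$. We get $z_n \in Z \cap M$ with $d(x,z_n)<1/n$, and these points converge to $x$.
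\end{proof}

\section{Main Theorem}\label{sec:main}
Throughout this section $X$ is a bisequential space, $H=H(\chi)$, $S$ is a stationary set of models, and $F:S \rightarrow X$ assigns to each $M$ a point generic over $M$. We also fix $c:[X]^2 \rightarrow l$, where $l<\omega$. A \emph{condition} is a stationary subset of $S$. For $x \in X$ and $i<l$ put
\[
K_i(x)=\{M \in S : F(M) \neq x \text{ and } c(x,F(M))=i\}.
\]
Since $F(M)\notin M$, the sets $K_i(x)$ for $i<l$ cover almost all of $S$. The next lemma is the only place in this section where (G1) is used.

\begin{Lemma}\label{lem:local}
Let $A \subseteq S$. For almost all $M \in A$, the set $A \cap F^{-1}(V)$ is stationary for every open $V \ni F(M)$.
\end{Lemma}
\begin{proof}
Let $\VV\in H$ be the family of open sets $V$ for which $A \cap F^{-1}(V)$ is non-stationary. By Lemma \ref{lem:normal}, for almost all $M \in A$ we have $\VV \in M$ and $F(M) \notin \bigcup(\VV \cap M)$. Then $F(M) \notin \bigcup \VV$ by (G1).
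\end{proof}

We now introduce the codes. The important point is that a code is an element of $H$, although the sets that it describes need not be.

\begin{Def}
For $\ZZ \subseteq \Pset(X)$ and $j<l$ let
\begin{align*}
L(\ZZ)&=\{M \in S : \forall Z \in M \cap \Pset(X)\ [F(M) \in Z \Rightarrow Z \in \ZZ]\},\\
R_j(\ZZ)&=\{M \in S : \forall Z \in M \cap \ZZ\ \exists x \in Z \cap M\ [c(x,F(M))=j]\}.
\end{align*}
A \emph{type} is a pair $\pi=\pr{j}{k}\in l \times l$. A \emph{code of type $\pi$} is a tuple $p=\langle j,k,\ZZ,\ZZ'\rangle$ with $\ZZ,\ZZ' \subseteq \Pset(X)$. For such $p$ let
\[
P_p=L(\ZZ)\cap R_k(\ZZ'), \qquad Q_p=R_j(\ZZ) \cap L(\ZZ').
\]
A pair $\pr{A}{B}$ of conditions is a \emph{$\pi$-rectangle} if $A \subseteq P_p$ and $B \subseteq Q_p$ for some code $p$ of type $\pi$.
\end{Def}

The next two lemmas say that rectangles are saturated in the sense of \cite{RT}, and that they are dense.

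\begin{Lemma}\label{lem:sat}
Let $\pr{A}{B}$ be a $\pr{j}{k}$-rectangle. Then $B \cap K_j(F(M))$ is stationary for almost all $M \in A$, and $A \cap K_k(F(M))$ is stationary for almost all $M \in B$.
\end{Lemma}
\begin{proof}
By symmetry we need only prove the first statement. Suppose $A \subseteq L(\ZZ)$ and $B \subseteq R_j(\ZZ)$. Let $Z$ be the set of $x\in X$ such that $B \cap K_j(x)$ is non-stationary. By Lemma \ref{lem:normal} there is $N \in B$ such that $Z \in N$ and $N \notin K_j(x)$ for all $x \in Z \cap N$. As $N \in R_j(\ZZ)$, it follows that $Z \notin \ZZ$. Therefore $F(M) \notin Z$ whenever $M \in L(\ZZ)$ and $Z \in M$.
\end{proof}

\begin{Lemma}\label{lem:dense}
For all conditions $A$ and $B$ there is a code $p$ such that $A \cap P_p$ and $B \cap Q_p$ are stationary.
\end{Lemma}
\begin{proof}
It is enough to find $j$ and $\ZZ$ such that $A \cap L(\ZZ)$ and $B \cap R_j(\ZZ)$ are stationary. A second application, to these two sets in the opposite order, then gives $k$ and $\ZZ'$.

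Suppose there are no such $j$ and $\ZZ$. We define conditions $A=A_0 \supseteq \dots \supseteq A_l$ and $B=B_0 \supseteq \dots \supseteq B_l$. Given $A_j$ and $B_j$, let $\ZZ$ consist of the $Z\subseteq X$ for which $A_j \cap F^{-1}(Z)$ is stationary. By Lemma \ref{lem:normal}, almost all members of $A_j$ lie in $L(\ZZ)$. So $B_j \cap R_j(\ZZ)$ is non-stationary. Pressing down, we find $Z_j \in \ZZ$ and a condition $B_{j+1} \subseteq B_j$ such that $c(x,F(N)) \neq j$ for all $N \in B_{j+1}$ and $x \in Z_j \cap N$. Put $A_{j+1}=A_j \cap F^{-1}(Z_j)$.

Finally choose $x \in F''A_l$, and then $N \in B_l$ with $x \in N$. We have $x \neq F(N)$, and $x \in Z_j\cap N$ for all $j<l$. So the pair $\{x,F(N)\}$ has no color, which is absurd.
\end{proof}

\begin{Def}
Let $M \in S$. An \emph{$M$-set} is a set $D$ with $M \in D$ which is a finite intersection of sets of the form $P_p$ or $Q_p$ with $p \in M$. The empty intersection is $S$.

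A \emph{fan} is a sequence $\bB=\langle B_n : n<\omega\rangle$ of conditions. A fan $\bB'$ \emph{refines} $\bB$, written $\bB' \leq \bB$, if there is a strictly increasing $h:\omega\rightarrow\omega$ with $B'_n \subseteq B_{h(n)}$ for all $n$. The fan $\bB$ \emph{converges to $M$} if for every $M$-set $D$ and every open $V \ni F(M)$ we have $B_n \subseteq D \cap F^{-1}(V)$ for all but finitely many $n$.
\end{Def}

There are countably many $M$-sets. Each is described by two finite sets of codes, and this description is an element of $M$. So Lemma \ref{lem:normal} can be applied with these descriptions as indices.

\begin{Lemma}\label{lem:fan}
For every condition $C$ there are $M \in C$, $i<l$, and a fan of subsets of $C \cap K_i(F(M))$ which converges to $M$.
\end{Lemma}
\begin{proof}
Apply Lemma \ref{lem:local} to $C \cap D$ for each finite intersection $D$ of sets $P_p$ and $Q_p$, and apply Lemma \ref{lem:normal} to the resulting sets of exceptions. We obtain $M \in C$ such that $C \cap D \cap F^{-1}(V)$ is stationary for every $M$-set $D$ and every open $V \ni F(M)$. The sets $Z \subseteq X$ such that $C \cap D \cap F^{-1}(V \cap Z)$ is non-stationary for some such $D$ and $V$ form a proper ideal. An ultrafilter on $X$ disjoint from this ideal converges to $F(M)$. Choose $Z_0 \supseteq Z_1 \supseteq \dotsb$ in it as in the definition of a bisequential space.

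Let $\langle D_n : n<\omega\rangle$ list the $M$-sets. The sets $B_n=C \cap \bigcap_{m \leq n}D_m \cap F^{-1}(Z_n)$ form a fan converging to $M$. There is $i<l$ such that $B_n \cap K_i(F(M))$ is stationary for infinitely many $n$, and these intersections form the required fan.
\end{proof}

We do not try to refine a fan so that all pairs of its terms are rectangles, since the first term would have to be shrunk infinitely often. The following notions serve as a substitute.

\begin{Def}
Let $\pi=\pr{j}{k}$ be a type and let $\bB$ be a fan.
\begin{enumerate}
\item A model $M\in S$ \emph{$\pi$-accepts} $\bB$ if there are $\bB' \leq \bB$ and codes $p_n \in M$ of type $\pi$ such that $M \in P_{p_n}$ and $B'_n \subseteq Q_{p_n} \cap K_j(F(M))$ for all $n$.
\item For a condition $A$, the pair $\pr{A}{\bB}$ is \emph{$\pi$-saturated} if for each $\bB' \leq \bB$, almost every $M \in A$ $\pi$-accepts $\bB'$.
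\item The fan $\bB$ is \emph{$\pi$-splitting} if for each $\bB' \leq \bB$ there are a condition $A$, included in a term of $\bB'$, and a fan $\bB'' \leq \bB'$ such that $\pr{A}{\bB''}$ is $\pi$-saturated.
\end{enumerate}
\end{Def}

Properties (2) and (3) persist when $A$ is shrunk and $\bB$ is refined. The \emph{failure} of (1) also persists when $\bB$ is refined.

\begin{Lemma}\label{lem:accept}
Let $\bB$ be a fan.
\begin{enumerate}
\item Almost every $M \in S$ $\pi$-accepts $\bB$ for some $\pi$.
\item If $\pr{A}{B_n}$ is a $\pi$-rectangle for every $n$, then $\pr{A}{\bB}$ is $\pi$-saturated.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $E_n$ be the set of $M\in S$ for which there is no code $p=\langle j,k,\ZZ,\ZZ'\rangle \in M$ such that $M \in P_p$ and $B_n \cap Q_p \cap K_j(F(M))$ is stationary. Suppose $E_n$ is stationary. By Lemma \ref{lem:dense} there is a code $p$ with $E_n \cap P_p$ and $B_n \cap Q_p$ stationary. By Lemma \ref{lem:sat}, for almost all $M \in E_n \cap P_p$ this code witnesses that $M \notin E_n$, a contradiction. So almost every $M$ lies outside all the $E_n$. For such $M$, choose a witnessing code $p_n$ for each $n$, and pass to a subsequence on which the type is constant.

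(2) The hypothesis is inherited by refinements, so it suffices to show that almost every $M \in A$ $\pi$-accepts $\bB$. Write $\pi=\pr{j}{k}$, and let $p_n$ witness that $\pr{A}{B_n}$ is a $\pi$-rectangle. By Lemma \ref{lem:sat}, for almost all $M \in A$ and for all $n$, we have $p_n \in M$ and the set $B'_n=B_n \cap K_j(F(M))$ is stationary.
\end{proof}

\begin{Lemma}\label{lem:splitting}
Every fan has a refinement which is $\pi$-splitting for some $\pi$.
\end{Lemma}
\begin{proof}
We first claim that for every condition $A$ and fan $\bB$ there are $A' \subseteq A$, $\bB' \leq \bB$ and $\pi$ such that $\pr{A'}{\bB'}$ is $\pi$-saturated. If not, go through the finitely many types in turn. At the step for $\pi$ the current pair is not $\pi$-saturated, so we can shrink the condition and refine the fan in such a way that no member of the condition $\pi$-accepts the fan. The last pair contradicts Lemma \ref{lem:accept}(1).

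Now suppose that the lemma fails for $\bB$, and go through the types again. At the step for $\pi$ the current fan is not $\pi$-splitting. So it has a refinement $\bB'$ for which there is no $\pi$-saturated pair $\pr{A}{\bB''}$ with $A$ included in a term of $\bB'$ and $\bB'' \leq \bB'$. This property passes to refinements of $\bB'$. The last fan and its first term contradict the claim.
\end{proof}

\begin{Def}
A member $M$ of a condition $C$ is an \emph{$\pr{i}{\pi}$-winner in $C$} if some $\pi$-splitting fan of subsets of $C \cap K_i(F(M))$ converges to $M$. We say that $\pr{i}{\pi}$ \emph{wins below} a condition $C_0$ if there is an $\pr{i}{\pi}$-winner in every condition $C \subseteq C_0$.
\end{Def}

\begin{Lemma}\label{lem:three}
Some $\pr{i}{\pi}$ wins below some condition.
\end{Lemma}
\begin{proof}
A winner in a subset of $C$ is a winner in $C$. So if the lemma failed, then shrinking once for each $\pr{i}{\pi}$ would produce a condition with no winners of any kind. This contradicts Lemmas \ref{lem:fan} and \ref{lem:splitting}.
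\end{proof}

Condition (G2) lets us identify two of the three colors.

\begin{Lemma}\label{lem:two}
Suppose that $X$ is first countable and that each $F(M)$ is strongly generic over $M$. Then there is a type $\pi=\pr{j}{k}$ such that $\pr{k}{\pi}$ wins below some condition.
\end{Lemma}
\begin{proof}
Fix a decreasing open base $\langle U_n(x) : n<\omega\rangle$ at each point $x$. Say that $\pr{\pi}{n}$ \emph{occurs in} $C$ if there is a $\pi$-rectangle $\pr{A}{B}$ with $A,B \subseteq C$ such that $F''A \subseteq U_n(F(M))$ for all $M \in B$.

We check that for each condition $C$ and each $n$, some $\pr{\pi}{n}$ occurs in $C$. Let $Z$ be the set of $y\in X$ such that $C \cap F^{-1}(V)$ is stationary for all open $V \ni y$. Almost every $M \in C$ contains $Z$ and the assignment of bases, and satisfies $F(M) \in Z$ by Lemma \ref{lem:local}. By (G2) there is $y \in Z \cap M \cap U_n(F(M))$. For large $m$, the set $V=U_m(y)$ belongs to $M$ and is included in $U_n(F(M))$. Pressing down, we may take $V$ to be the same for all $M$ in a condition $B \subseteq C$. Now apply Lemma \ref{lem:dense} to $C \cap F^{-1}(V)$ and $B$.

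It follows that there are $\pi=\pr{j}{k}$ and a condition $C_0$ such that $\pr{\pi}{n}$ occurs in $C$ for all $n$ and all conditions $C \subseteq C_0$. Otherwise we could shrink once for each type $\pi$, excluding some $\pr{\pi}{n_\pi}$, and the previous paragraph would fail for the last condition and $n=\max_\pi n_\pi$.

We claim that for every $C \subseteq C_0$ and every $n$, almost every $M \in C$ contains a code $p$ of type $\pi$ such that
\begin{equation}\label{eq:two}
M \in Q_p \quad\text{and}\quad C \cap P_p \cap F^{-1}(U_n(F(M))) \cap K_k(F(M)) \text{ is stationary}.
\end{equation}
If the set of exceptions were stationary, then $\pr{\pi}{n}$ would occur in it, by way of a rectangle $\pr{A}{B}$ with a code $p$. By Lemma \ref{lem:sat}, almost every $M \in B$ would contain $p$ and satisfy \eqref{eq:two}. This contradiction proves the claim.

Let $C \subseteq C_0$ be a condition. By Lemma \ref{lem:normal} there is $M \in C$ which satisfies the conclusion of the claim for $C \cap D$ and $n$, for every $M$-set $D$ and every $n$. List the $M$-sets as $\langle D_n : n<\omega\rangle$. Recursively, let $D'_n$ be the $M$-set $\bigcap_{m \leq n}D_m \cap \bigcap_{m<n}Q_{p_m}$, and choose $p_n \in M$ of type $\pi$ such that $M \in Q_{p_n}$ and
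\[
B_n=C \cap D'_n \cap P_{p_n} \cap F^{-1}(U_n(F(M))) \cap K_k(F(M))
\]
is stationary. The fan $\bB$ converges to $M$. For $m<n$ the code $p_m$ shows that $\pr{B_m}{B_n}$ is a $\pi$-rectangle. Every $\bB' \leq \bB$ inherits this property, so the pair $\pr{B'_0}{\langle B'_{n+1} : n<\omega\rangle}$ is $\pi$-saturated by Lemma \ref{lem:accept}(2). Thus $\bB$ is $\pi$-splitting, and $M$ is a $\pr{k}{\pi}$-winner in $C$.
\end{proof}

We can now build the copy of $\Q$. Each point chosen so far keeps a fan, from which the later points near it will be drawn.

\begin{Theorem}\label{thm:construction}
Let $\pi=\pr{j}{k}$ and suppose that $\pr{i}{\pi}$ wins below $C_0$. Then there is a copy $Y \subseteq X$ of $\Q$ with $c''[Y]^2 \subseteq \{i,j,k\}$.
\end{Theorem}
\begin{proof}
Fix numbers $a(s)<s$, for $1 \leq s<\omega$, such that each natural number equals $a(s)$ for infinitely many $s$. At stage $s$ we choose a model $M_s$ and put $x_s=F(M_s)$. At the end of stage $s$ we also have a linear order $\lhd$ on $\{0,\dots,s\}$, pairwise disjoint open sets $O^s_b \ni x_b$ for $b\leq s$, and fans $\bB^b$ of subsets of $C_0$ for $b \leq s$. The fans will be refined at later stages without being renamed. We maintain the following for all $b,d \leq s$:
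\begin{enumerate}
\item $\bB^b$ is $\pi$-splitting, converges to $M_b$, and has all its terms included in $F^{-1}(O^s_b)$;
\item every term of $\bB^b$ is included in $K_i(x_d) \cup K_j(x_d) \cup K_k(x_d)$;
\item if $b \lhd d$, then for each $n$, $\pr{B^b_m}{B^d_n}$ is a $\pi$-rectangle for all but finitely many $m$;
\item if $b \lhd d$, then $\pr{B^b_m}{\bB^d}$ is $\pi$-saturated for each $m$.
\end{enumerate}
All four properties survive arbitrary refinements of the fans. At stage $0$ take an $\pr{i}{\pi}$-winner $M_0$ in $C_0$, a fan $\bB^0$ witnessing this, and $O^0_0=X$.

Consider a stage $s \geq 1$ and write $a=a(s)$. As $\bB^a$ is $\pi$-splitting, there is a condition $A$, included in a term of $\bB^a$, which forms a $\pi$-saturated pair with a refinement of $\bB^a$. For each $b \lhd a$, use (3) to delete finitely many terms of $\bB^b$ so that every $\pr{B^b_m}{A}$ is a $\pi$-rectangle. For $a \lhd d$, the pair $\pr{A}{\bB^d}$ is $\pi$-saturated by (4). Replace $\bB^a$ by the refinement just mentioned, so that this holds for $d=a$ too. By Lemma \ref{lem:sat} and the definition of saturation, almost every $M \in A$ has these two properties:
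\begin{itemize}
\item $B^b_m \cap K_k(F(M))$ is stationary for all $b \lhd a$ and all $m$;
\item $M$ $\pi$-accepts $\bB^d$ whenever $a \unlhd d$.
\end{itemize}
Let $A'$ be the set of such $M$. Choose an $\pr{i}{\pi}$-winner $M_s$ in $A'$, with a witnessing fan $\bB^s$. By (2), for each $d<s$ we have $x_s \neq x_d$ and $c(x_d,x_s) \in \{i,j,k\}$.

For $b \lhd a$, replace each $B^b_m$ by $B^b_m \cap K_k(x_s)$. For $a \unlhd d$, replace $\bB^d$ by a refinement witnessing that $M_s$ $\pi$-accepts it. Insert $s$ into $\lhd$ immediately before $a$. Both $x_a$ and $x_s$ lie in $O^{s-1}_a$. Choose disjoint open neighborhoods $O^s_a$ and $O^s_s$ of these points inside that set, and let $O^s_b=O^{s-1}_b$ for the other $b$. Finally, delete a non-empty finite initial segment from every fan, long enough to secure (1).

Property (2) holds by these replacements and because the terms of $\bB^s$ are included in $A \cap K_i(x_s)$. We check (3) and (4) for the pairs involving $s$. If $b \lhd s$, then $b \lhd a$, so all the pairs $\pr{B^b_m}{B^s_n}$ are $\pi$-rectangles. This gives (3), and (4) follows by Lemma \ref{lem:accept}(2). If $s \lhd d$, then $a \unlhd d$, and (4) holds because $B^s_m \subseteq A$. For (3), fix $n$. By acceptance there is a code $p \in M_s$ of type $\pi$ with $M_s \in P_p$ and $B^d_n \subseteq Q_p$. Then $P_p$ is an $M_s$-set, so $B^s_m \subseteq P_p$ for all but finitely many $m$. This completes stage $s$.

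Let $Y=\{x_s : s<\omega\}$. We have seen that $c''[Y]^2 \subseteq \{i,j,k\}$, and it remains to identify the topology of $Y$. For $b \leq s$, let $Y^s_b$ consist of $x_b$ and of those $x_t$, $t>s$, for which $b$ is the first number $\leq s$ in the sequence $t,a(t),a(a(t)),\dotsc$. By induction on such $t$, the model $M_t$ and all members of the terms of $\bB^t$ belong to terms of $\bB^b$ as it stood at the end of stage $s$. In particular $Y^s_b \subseteq O^s_b$. The sets $Y^s_b$ for $b \leq s$ cover $Y$, so they form a partition of $Y$ into relatively clopen sets.

Let $V$ be an open neighborhood of $x_b$. The fan $\bB^b$ converges to $M_b$ and loses its first term at every stage. So from some stage $s$ on, all of its terms are included in $F^{-1}(V)$, and then $Y^s_b \subseteq V$. Thus the sets $Y^s_b$ for $s\geq b$ form a base at $x_b$ in $Y$. So $Y$ has a countable clopen base and is metrizable. It has no isolated points, because $x_t \in Y^s_b$ whenever $t>s$ and $a(t)=b$. By Sierpi\'nski's theorem, $Y$ is a copy of $\Q$.
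\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (1), Lemma \ref{lem:generic} provides $S$ and $F$. Lemma \ref{lem:three} and Theorem \ref{thm:construction} then give $\deg(X) \leq 3$. In case (2), choose $S$ and $F$ with each $F(M)$ strongly generic, and use Lemma \ref{lem:two} in place of Lemma \ref{lem:three} to get $\deg(X) \leq 2$. The lower bound is part of Theorem \ref{thm:lower}, which is proved next.
\end{proof}

\section{Lower bounds}
We begin with a version of Sierpi\'nski's coloring. One for metrizable spaces appears in the published version of \cite{RT}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Identify the set $X$ with an ordinal. Also well-order the pairs $\pr{V}{W}$ of disjoint open sets. For $x<y$, take the first pair such that one of $x,y$ is in $V$ and the other is in $W$. Let $c(x,y)=0$ if $x \in V$, and $c(x,y)=1$ otherwise.

Let $Y$ be a copy of $\Q$. Replace $Y$ by a non-empty open subset $O$ of $Y$ for which $\sup\{y+1 : y \in O\}$ is least. Then, for every $y \in Y$, each non-empty open $O \subseteq Y$ has a point above $y$, as one sees by applying the minimality to $O \setminus \{y\}$. Let $\pr{V}{W}$ be the first pair both of whose sets meet $Y$, and put $Y_0=Y \cap V$ and $Y_1=Y \cap W$. For $e<2$, we have $c(x,y)=e$ whenever $x \in Y_e$, $y \in Y_{1-e}$ and $x<y$. So both colors occur on $Y$.

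Now let $X$ be regular and left-separated by $<$. Choose closed neighborhoods $U_x$ of the points $x$ with $U_x\subseteq \{y : y \geq x\}$. Change the color of $x<y$ to $2$ when $y \in U_x$. The color $2$ occurs on $Y$ because $Y$ has no isolated points. For $e<2$, choose $z \in Y_{1-e}$ and then $x \in Y_e$ above $z$. The set $Y_{1-e} \setminus U_x$ is open in $Y$ and contains $z$, so it contains a point $y>x$. Then $c(x,y)=e$.
\end{proof}

The coloring in the next lemma counts oscillations by repeatedly undoing the last step. This idea is due to Baumgartner \cite{baum}; see also \cite{RT2}.

\begin{Lemma}\label{lem:osc}
Suppose that $X=\bigcup_{m<\omega}X_m$, and that for each $m$ there is a fragmented $\varphi_m:X \rightarrow \omega_1$ such that no point of $X_m$ is an accumulation point of a fiber of $\varphi_m$. Then some $c:[X]^2 \rightarrow \omega$ takes all values on every copy of $\Q$.
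\end{Lemma}
\begin{proof}
The hypothesis implies that each $X_m$ is scattered. Let $\ell(x)$ be the least $m$ with $x \in X_m$, and put $s(x)=\langle \varphi_m(x) : m<\ell(x)\rangle$. Finite unions of scattered sets are scattered, so $\ell$ is unbounded on every copy of $\Q$.

For $\beta<\omega_1$ fix a surjection $e_\beta:\omega \rightarrow \beta+1$ with $e_\beta(0)=\beta$. For $\sigma \in \omega_1^{<\omega}$ let
\[
f(\sigma)=\{e_\beta(n) : \beta \in \ran(\sigma),\ n<|\sigma|\}.
\]
This finite set includes $\ran(\sigma)$ and grows when $\sigma$ is extended. Let $\tau/\sigma$ be the longest initial segment of $\tau$ whose entries all lie in $f(\sigma)$. By recursion on $|\sigma|+|\tau|$ define
\[
o(\sigma,\tau)=\begin{cases}0 & \text{if } \tau/\sigma=\tau,\\ 1+o(\tau/\sigma,\sigma) & \text{otherwise.}\end{cases}
\]
If $\ell(x)<\ell(y)$, let $c(x,y)=\max\{o(s(x),s(y))-2,\,0\}$. Give the remaining pairs color $0$.

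Let $Y$ be a copy of $\Q$. Let $Y_\sigma$ be the interior, in $Y$, of the set of $y\in Y$ with $\varphi_m(y)=\sigma(m)$ for all $m<|\sigma|$. Consider the tree $T=\{\sigma : Y_\sigma \neq \emptyset\}$. Every $\sigma \in T$ is an initial segment of $s(y)$ for points $y \in Y$ with $\ell(y)$ arbitrarily large.

Call a node \emph{wide} if it has infinitely many immediate successors in $T$. We claim that every $\sigma \in T$ has a wide extension. Choose $y \in Y_\sigma$ and $r>\max\{|\sigma|,\ell(y)\}$. As the $\varphi_m$ are fragmented, the sets $Y_\tau$ with $\sigma \subseteq \tau \in T$ and $|\tau|=r$ have dense union in $Y_\sigma$. Each of them lies in a fiber of $\varphi_{\ell(y)}$, so none accumulates at $y$. Since $y$ is not isolated, there are infinitely many such $\tau$. The claim follows.

For $\sigma \in T$ let $\gamma(\sigma)=\sup\{\beta+1 : \beta \in \ran(\tau),\ \sigma \subseteq \tau \in T\}$. Fix $\rho \in T$ with $\gamma(\rho)$ least. If $\sigma,\tau \in T$ extend $\rho$, then $\gamma(\sigma)=\gamma(\rho)$, so some extension of $\sigma$ has an entry at least as large as all entries of $\tau$. Extending further, we find a wide $\sigma' \supseteq \sigma$ with $\ran(\tau) \subseteq f(\sigma')$. We can therefore choose wide nodes $\sigma_r\supseteq\rho$ for $r<\omega$, with $\sigma_0=\sigma_1$, such that for all $r$
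\[
\ran(\sigma_r) \subseteq f(\sigma_{r+1}) \quad\text{and}\quad \sigma_r\cat\langle\alpha\rangle \subseteq \sigma_{r+2} \text{ for some } \alpha \notin f(\sigma_{r+1}).
\]
Then $\sigma_{r+2}/\sigma_{r+1}=\sigma_r$, so $o(\sigma_r,\sigma_{r+1})=r$ by induction.

Given $r$, choose $x \in Y$ with $\sigma_{r+2} \subseteq s(x)$. As $\sigma_{r+1}$ is wide, there are $\alpha \notin f(s(x))$ and $y \in Y$ with $\sigma_{r+1}\cat\langle\alpha\rangle \subseteq s(y)$ and $\ell(y)>\ell(x)$. Now $s(y)/s(x)=\sigma_{r+1}$ and $s(x)/\sigma_{r+1}=\sigma_r$. Hence $o(s(x),s(y))=r+2$ and $c(x,y)=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
We verify the hypothesis of Lemma \ref{lem:osc}. Reducing the resulting coloring modulo $l$, for each $l$, then gives $\deg(X)=\infty$.

Suppose first that $|X| \leq \aleph_1$, and write $X=\bigcup_m X_m$ with each $X_m$ scattered. Fix $m$. There are a well-ordering $<_m$ of $X_m$ and open sets $V_x \ni x$, for $x \in X_m$, such that $V_x$ contains no $y >_m x$. For $x \in X_m$ and $z \in V_x \setminus \{x\}$, choose an open $W_{x,z} \ni z$ whose closure is included in $V_x \setminus \{x\}$. Well-order the pairs $\pr{x}{z}$ lexicographically, using $<_m$ in the first coordinate. Let $\varphi_m(w)$ be the first pair with $w \in W_{x,z}$, or a default value if there is none. This function is fragmented, and its values can be identified with countable ordinals. Let $y \in X_m$. If $x \leq_m y$, then the fiber of $\pr{x}{z}$ lies in $W_{x,z}$, whose closure omits $y$. All other fibers are disjoint from $V_y \setminus \{y\}$. So no fiber accumulates at $y$.

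Suppose next that $X$ is first countable and hereditarily paracompact. Then every open cover of a subspace has a $\sigma$-disjoint open refinement \cite[Section 5.1]{eng}. We recall why a scattered $Z \subseteq X$ is $\sigma$-discrete (compare \cite{nyikos}). Let $G$ be the union of the relatively open $\sigma$-discrete subsets of $Z$. A $\sigma$-disjoint refinement of this cover shows that $G$ is $\sigma$-discrete. An isolated point of $Z \setminus G$ would then belong to $G$, so $Z=G$.

Thus $X$ is $\sigma$-discrete. Cover each discrete piece by open sets meeting it in one point, and take a $\sigma$-disjoint open refinement. This lets us write $X=\bigcup_m X_m$ so that, for each $m$, the points $x \in X_m$ have pairwise disjoint open neighborhoods $W^m_x$. Let $\langle U_n(x) : n<\omega\rangle$ be a base at $x$. Let $\varphi_m(w)$ be the least $n$ such that
\[
w \in \bigcup_{x \in X_m}\bigl(W^m_x \setminus \overline{U_n(x)}\bigr),
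\]
or $\omega$ if there is none. This function is fragmented. For $x \in X_m$, the fiber of $n<\omega$ is disjoint from $W^m_x \cap U_n(x)$, and the fiber of $\omega$ meets $W^m_x$ only in $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forcing}]
Forcing preserves regularity, first countability and $\sigma$-scatteredness. Clearly (2) implies (3). If (1) fails, collapse $|X|$ to $\aleph_1$ with countable conditions and apply Theorem \ref{thm:infinite} to see that (3) fails. By Theorem \ref{thm:main}, it remains to show that a $\sigma$-closed forcing $\PP$ preserves (1).

Suppose that (1) holds, but $p\in\PP$ forces $X=\bigcup_m \dot Z_m$ with each $\dot Z_m$ scattered. By Lemma \ref{lem:generic}, applied with a large $\chi$, there is a point $x$ generic over a model $M$ containing all these objects. We claim that for each $m$ and each $q \leq p$ in $M$, some $r \leq q$ in $M$ forces $x \notin \dot Z_m$. This suffices, because a lower bound of a decreasing sequence of such conditions forces $x\notin\bigcup_m \dot Z_m$.

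Write $\dot Z^{(\alpha)}$ for the $\alpha$th Cantor--Bendixson derivative of the space $\dot Z_m$. Choose $r \leq q$, an open $V \ni x$ and an ordinal $\alpha$, all in $M$, such that $r$ forces $V \cap \dot Z^{(\alpha)}=\emptyset$, with $\alpha$ as small as possible. Such triples exist, for instance with $V=X$. Let $\VV \in M$ be the family of open sets $W$ for which there are $r' \leq r$, $\beta<\alpha$ and $z \in X$ such that $r'$ forces $W \cap \dot Z^{(\beta)} \subseteq \{z\}$.

Suppose some extension of $r$ forces $x \in \dot Z_m$. Extend it to decide the rank $\beta<\alpha$ of $x$ and a ground model neighborhood isolating $x$ in $\dot Z^{(\beta)}$. This shows that $x \in \bigcup\VV$. By (G1) and elementarity there are $W,r',\beta,z \in M$ as in the definition of $\VV$, with $x \in W$. Since $x \neq z$, the triple $r'$, $W \setminus \{z\}$, $\beta$ contradicts the minimality of $\alpha$. So $r$ forces $x \notin \dot Z_m$.
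\end{proof}

\section{A space of degree four}
In this section we prove Theorem \ref{thm:four}. The space is an iterated variant of the Mr\'owka--Isbell space of an almost disjoint family. Let $\kappa>\omega$ be strongly compact, so that every $\kappa$-complete filter extends to a $\kappa$-complete ultrafilter. All ultrafilters in this section are $\kappa$-complete.

\begin{Lemma}\label{lem:lift}
Let $g_k:P \rightarrow J$ for $k<\omega$, and let $\UU$ be an ultrafilter on $J$. If $\bigcap_k g_k^{-1}(A) \neq \emptyset$ for all $A \in \UU$, then some ultrafilter on $P$ is mapped to $\UU$ by every $g_k$.
\end{Lemma}
\begin{proof}
The sets $\bigcap_k g_k^{-1}(A)$ generate a $\kappa$-complete filter. Extend it to an ultrafilter.
\end{proof}

We apply this lemma three times. Let $\UU_0$ be a non-principal ultrafilter on $\kappa$. Let $E_0$ be a maximal family of injections $\omega \rightarrow \kappa$ whose ranges have pairwise finite intersections. Every $A\in\UU_0$ meets one of these ranges in an infinite set. So the lemma applies to the maps $\pr{e}{h} \mapsto e(h(k))$, where $e \in E_0$ and $h:\omega \rightarrow \omega$ is injective. As $2^{\aleph_0}<\kappa$, the resulting ultrafilter concentrates on a single $h$. We obtain a family $E=\{e \circ h : e \in E_0\}$ of injections with almost disjoint ranges, and an ultrafilter $\UU_1$ on $E$ which every evaluation $e \mapsto e(k)$ maps to $\UU_0$.

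A \emph{label} is a sequence $a=\langle a_k : k<\omega\rangle \in E^\omega$ such that $a_k(k)$ has the same value $a^*$ for all $k$. Let $L$ be the set of labels. The terms of a label are distinct, since the members of $E$ are injective. If $A \in \UU_1$, then the sets $\{e(k) : e \in A\}$ for $k<\omega$ lie in $\UU_0$ and so have a common point. Hence some label has all its terms in $A$. Lemma \ref{lem:lift} gives an ultrafilter $\UU_2$ on $L$ which every map $a \mapsto a_k$ sends to $\UU_1$.

A \emph{block} is a sequence $\langle e,a^0,a^1,\dots\rangle$ with $e \in E$, $a^k \in L$ and $(a^k)_k=e$ for all $k$. Its labels are distinct, because $(a^k)^*=e(k)$. If $A \in \UU_2$, then the sets $\{a_k : a \in A\}$ lie in $\UU_1$ and have a common point. Hence some block has all its labels in $A$. Lemma \ref{lem:lift} gives an ultrafilter $\WW$ on the set of blocks which is mapped to $\UU_2$ by taking the $k$th label, for every $k$.

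Let $X=L^{<\omega}\times E$. For $x=\pr{\sigma}{e}\in X$ and $n<\omega$ put
\[
W_n(x)=\{x\} \cup \{\pr{\tau}{e'}\in X : \exists a \in L\ \exists k \geq n\ [\sigma\cat\langle a\rangle \subseteq \tau \text{ and } a_k=e]\}.
\]

\begin{Lemma}
The sets $W_n(x)$ form a point-countable clopen base for a $\sigma$-discrete Hausdorff topology on $X$.
\end{Lemma}
\begin{proof}
If $y \in W_n(x)\setminus\{x\}$, then $W_0(y) \subseteq W_n(x)$. So these sets form a base. Also $\bigcap_n W_n(x)=\{x\}$. Let $x=\pr{\sigma}{e}$ and $y=\pr{\tau}{e'} \notin W_n(x)$. We find $m$ with $W_m(y) \cap W_n(x)=\emptyset$. If $\tau \not\subseteq \sigma$, take $m=0$. If $\tau \subsetneq \sigma$, take $m$ above the position, if any, at which $e'$ occurs in the label $\sigma(|\tau|)$. If $\tau=\sigma$, then $e' \neq e$, and we take $m$ so that $e'(k) \notin \ran(e)$ for all $k \geq m$. Thus the basic sets are clopen and $X$ is Hausdorff.

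If $\pr{\tau}{e'}\in W_n(\pr{\sigma}{e})$ and the two points differ, then $\sigma \subsetneq \tau$ and $e$ is a term of $\tau(|\sigma|)$. So the base is point-countable. Finally, each set $L^r \times E$ is discrete.
\end{proof}

\begin{Lemma}
$\deg(X) \leq 4$.
\end{Lemma}
\begin{proof}
Let $c:[X]^2 \rightarrow l$. Well-order $\omega^{<\omega}$ first by length and then lexicographically. Any assignment of blocks $b_u=\langle e_u,a^0_u,a^1_u,\dots\rangle$ to the nodes $u \in \omega^{<\omega}$ determines distinct points
\[
x_u=\bigl\langle \langle a^{u(r)}_{u\upharpoonright r} : r<|u|\rangle,\ e_u\bigr\rangle.
\]
Note that $x_v \in W_k(x_u)$ whenever $u\cat\langle k\rangle \subseteq v$.

For $u \neq v$, list all initial segments of $u$ and of $v$, including $u$ and $v$ themselves, in increasing order as $w_1,\dots,w_n$. Then $c(x_u,x_v)$ is a function of $\langle b_{w_1},\dots,b_{w_n}\rangle$. Let $d(u,v)$ be the value which this function takes on a set in the Fubini power $\WW^n$, the first coordinate being outermost.

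We can choose the blocks so that $c(x_u,x_v)=d(u,v)$ for all $u \neq v$. To do so, proceed by recursion along the well-ordering. For each of the countably many sets just mentioned, keep its section over the blocks already chosen in the appropriate power of $\WW$. Each step requires meeting only countably many members of $\WW$.

If $u \subsetneq v$, then $d(u,v)$ depends only on $\langle |u|,v(|u|),|v|\rangle$. If $u$ and $v$ first differ at $r$, with $u(r)<v(r)$, then $d(u,v)$ depends only on $\langle r,u(r),v(r),|u|,|v|\rangle$. Indeed, these numbers determine how the initial segments of $u$ and $v$ are interleaved. Any other entry of $u$ or $v$ only selects a label from a block that is used in no other way, and each such selection maps $\WW$ to the same ultrafilter $\UU_2$. By Ramsey's theorem there is an infinite $I \subseteq \omega$ such that, when the displayed numbers are distinct members of $I$, the value $d(u,v)$ depends only on their relative order.

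Build $R \subseteq \omega^{<\omega}$ one node at a time, starting from a node whose length is in $I$. At each step, take a node $u$ already in $R$ and add a child $v=u\cat\langle k,0,\dots,0\rangle$, where $k<|v|$ are members of $I$ larger than all numbers used before. Arrange that every node gets infinitely many children. Then $Y=\{x_u : u \in R\}$ is countable, regular, first countable, and has no isolated points. So it is a copy of $\Q$. Comparable pairs from $R$ have the single pattern $|u|<v(|u|)<|v|$. For incomparable pairs, the two smallest of the five numbers are $r<u(r)$, and the other three are distinct and satisfy $v(r)<|v|$. This leaves three patterns. Hence $|c''[Y]^2| \leq 4$.
\end{proof}

The following lemma completes the proof of Theorem \ref{thm:four}.

\begin{Lemma}
$\deg(X) \geq 4$.
\end{Lemma}
\begin{proof}
Call $|\sigma|$ the length of the point $\pr{\sigma}{e}$, and fix a linear order on $L$. Pairs of points of equal length get color $0$. Consider points $\pr{\sigma}{e}$ and $\pr{\tau}{e'}$ with $|\sigma|<|\tau|$. If $\sigma \subseteq \tau$, the pair gets color $3$. Otherwise let $a$ and $a'$ be the entries of $\sigma$ and $\tau$ at the first place where they differ. The pair gets color $2$ if $a_i \neq a'_j$ for all $i,j \leq |\sigma|$. In the remaining case it gets color $0$ if $a<a'$, and color $1$ if $a'<a$.

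Let $Y$ be a copy of $\Q$ and fix $z=\pr{\rho}{e} \in Y$. As $z$ is not isolated, for infinitely many $k$ there is a label $a^k$ with $(a^k)_k=e$ such that
\[
Y_k=\{\pr{\tau}{e'} \in Y : \rho\cat\langle a^k\rangle \subseteq \tau\} \neq \emptyset.
\]
We consider only such $k$. Each $Y_k$ is open in $Y$, so it has points of arbitrarily large length. The point $z$ has color $3$ with any point of $Y_k$. For $k<k'$, take $x \in Y_k$ and $y \in Y_{k'}$ of different lengths, both greater than $k'$. Since $(a^k)_k=(a^{k'})_{k'}$, their color is $0$ or $1$. Both values are obtained by choosing which of the two points is longer.

Finally fix $k$ and $x \in Y_k$, of length $n$. Choose $k' \neq k$ so that $e(k')$ lies outside the finite set $\{(a^k)_i(j) : i,j \leq n\}$, and choose $y \in Y_{k'}$ longer than $x$. If $(a^k)_i=(a^{k'})_j$ with $i,j \leq n$, then $(a^k)_i(j)=(a^{k'})^*=e(k')$, contrary to the choice of $k'$. So $\{x,y\}$ has color $2$.
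\end{proof}

\end{document}
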